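\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\To}{\longrightarrow}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

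\begin{document}

\title[A converse to local class field theory]
{Ramification filtration and a converse to local class field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{local field, Galois group, ramification filtration, class field theory}
\subjclass[2020]{11S15, 11S20, 11S31}

\begin{abstract}
By theorems of Mochizuki and Abrashkin, a local field $K$ is determined by its
absolute Galois group together with the upper ramification filtration. We
determine which filtered profinite groups arise in this way. A filtration on a
profinite group $G$ induces a filtration on the abelianisation of each open
subgroup. We prove that if these filtered abelian groups have the formal
properties predicted by local class field theory (Hasse--Arf, compatibility
with transfer and with conjugation), then $G$ is the Galois group of a
$p$-closed extension of a unique local field, and the given filtration is the
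ramification filtration. No field is assumed to exist: it is constructed from
$G$, and multiplication by its elements appears as a quotient of two cup
products. The result holds for all primes $p$ and covers both equal and mixed
characteristic. In particular, for each $q$ exactly one filtered pro-$p$-group
which is not finitely generated satisfies the conditions, namely the Galois
group of the maximal $p$-extension of $\F_q((t))$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a local field with residue field $\F_q$ of characteristic $p$, let
$\Gamma_K$ be its absolute Galois group, and let $\Gamma_K^{(v)}$, $v\ge 0$, be
the ramification subgroups in the upper numbering, \cite{Se}. The profinite
group $\Gamma_K$ has been studied in great detail, cf.\ \cite{De, Ko, JW}, but
it does not determine $K$, cf.\ \cite{JR}. The missing information is contained
in the filtration. Mochizuki \cite{Mo} (in characteristic $0$) and Abrashkin
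\cite{Ab2, Ab3} (in any characteristic) proved that every isomorphism of
filtered groups $\Gamma_K\simeq\Gamma_{K'}$ comes from an isomorphism of fields.

Thus local fields can be regarded as filtered profinite groups of a special
kind, and one wants to know which kind. This is a form of the problem of
describing the ramification filtration. As is recalled in the introduction to
\cite{Ab4}, Shafarevich viewed this filtration as a unique object whose
structure ought to be understood. One approach is to look for explicit
generators. It was carried out modulo $p$-th commutators in \cite{Ab1} for
fields of characteristic $p$, and in \cite{Ab4} the answer was expressed through
differential forms on Fontaine's $\phi$-modules. Another approach is to look
for properties which characterise the filtered group. This paper gives such a
characterisation for the whole group $\Gamma_K$.

Let $G$ be any profinite group with a filtration. Herbrand's formalism provides
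each open subgroup $U\subset G$, and hence its abelianisation $U^{ab}$, with a
filtration. If $G=\Gamma_K$, then class field theory tells us three things about
these filtrations. Their jumps occur at the integers and have known orders. The
transfer multiplies the level of an element by the ramification index. An
automorphism of order $p$ with break $b$ moves elements only by terms which lie
$b$ steps deeper. Our main result, Theorem \ref{T1.1}, says that the converse
holds: a filtered group with these properties (and with the expected unramified
quotient) is a Galois group over a local field, with its ramification
filtration. In this sense all of the non-abelian ramification theory of local
fields is a formal consequence of the abelian theory. If $G^{ab}$ is finitely
generated, or if $p=2$, the third property is not needed.

The closest earlier result known to us is the theory of Demushkin formations of
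Koch \cite{Ko} and Jannsen--Wingberg \cite{JW}. For odd $p$ it characterises the
Galois group of a $p$-adic field, without its filtration, by axioms which also
come from class field theory. It is a uniqueness theorem for groups and does not
produce a field. The reconstruction theorems in \cite{Mo, Ab2, Ab3, Hy} start
from a group which is already known to be a Galois group. The results of
\cite{EF, Di} start from a field with a prescribed Galois group, and Saito
\cite{Sa} characterises ramification filtrations on the Galois groups of given
fields. What is new in Theorem \ref{T1.1} is the existence of the field.
Uniqueness comes out of the same construction, which gives another proof of the
theorems of Mochizuki and Abrashkin.

The proof goes as follows. From the deep parts of the groups $U^{ab}$ we build
a $G$-module $\A$ with a valuation; it will be the additive group of the field.
For a suitable character $\chi$ we show that the cup product $x\mapsto\chi\cup x$
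identifies the invariants of $\A$ with a part of its cohomology, and we compute
exactly what it does to valuations. Given two characters, the equation
$\chi'\cup x=\chi\cup y$ then defines an operator $x\mapsto y$. By functoriality
of cohomology it commutes with all bounded equivariant endomorphisms of $\A$.
A counting argument shows that there are enough such operators to form a field.

In characteristic $0$ this argument is modelled on Tate's computation of
$H^1(K,\mathbb{C}_p)$, \cite{Ta}, and on Sen's weights, \cite{Sen}; the point
is that it can be carried out without a multiplication. The idea that a
$p$-adic field is the ring of equivariant endomorphisms of $\mathbb{C}_p$ is
due to Fontaine \cite{Fo}. In characteristic $p$ a different argument is
needed, and we use characters of order $p$ whose breaks tend to infinity. The
guiding picture, which is not used in the proofs, is close to that of
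\cite{Ab4}: such a character behaves like a differential form, and the quotient
of two differential forms is a scalar.

\section{Statement of the main result} \label{S1}

\subsection{General notation} \label{S1.1}

We fix a prime number $p$ and a power $q>1$ of $p$. A local field is a complete
discrete valuation field with finite residue field. A Galois extension $E/K$ is
\emph{$p$-closed} if $E$ has no cyclic extensions of degree $p$. Examples are
the separable closure $K^{sep}$ and the maximal $p$-extension $K(p)$.

The letters $U,V,W$ always denote open subgroups of a profinite group $G$, and
characters are continuous. We set $A_U=U^{ab}$ and write this group additively.
For $V\subset U$ we have the natural map $N:A_V\to A_U$ and the transfer
$\Ver:A_U\to A_V$. Recall that $N\circ\Ver$ is multiplication by $[U:V]$. The
group $G$ acts by conjugation on the direct limit of the groups $A_U$ along the
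transfers, and in this limit $N$ becomes the trace $\Tr_{U/V}=\sum_{g\in U/V}g$.

\subsection{Filtered groups} \label{S1.2}

\begin{definition}
A \emph{filtered group} is a profinite group $G$ with a decreasing family of
closed normal subgroups $G^{(v)}$, $v\in\R_{\ge0}$, such that
$\bigcap_vG^{(v)}=1$ and $G^{(v)}=\bigcap_{u<v}G^{(u)}$ for $v>0$.
\end{definition}

By compactness, every open subgroup $U$ contains $G^{(v)}$ for large $v$. Set
$$e_U=[G^{(0)}:G^{(0)}\cap U],\qquad f_U=[G:UG^{(0)}],\qquad q_U=q^{f_U},$$
$$m_U(s)=[G^{(s)}:G^{(s)}\cap U],\qquad
\psi_U(v)=e_U\int_0^v\frac{ds}{m_U(s)}\,.$$
We make $U$ a filtered group by the rule
$$U^{(\psi_U(v))}=U\cap G^{(v)}.$$
If $V\subset U$ and $\psi_{V/U}$ is the corresponding function for the filtered
group $U$, then a change of variable gives $\psi_V=\psi_{V/U}\circ\psi_U$. So $G$
and $U$ induce the same filtration on $V$. Denote by $A_U^{(v)}$ the image of
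$U^{(v)}$ in $A_U$, and set $\gr^nA_U=A_U^{(n)}/A_U^{(n+1)}$.

If $K$ is a local field, we always provide $\Gal(E/K)$ with the upper
ramification filtration. For $U=\Gal(E/L)$ the function $\psi_U$ is then the
Herbrand function of $L/K$, and the induced filtration on $U$ is its own upper
ramification filtration, cf.\ \cite[Ch.\,IV]{Se}, \cite[\S1]{Wi}.

\subsection{The class field conditions} \label{S1.3}

Consider the following conditions on a filtered group $G$. They are imposed
for all open subgroups $V\subset U$ and all integers $n\ge1$.
\medskip

{\bf (C0)} {\it The group $G/G^{(0)}$ is procyclic, and its pro-$p$-part is
infinite.}
\medskip

{\bf (C1)} {\it $A_U^{(v)}=A_U^{(n)}$ for $n-1<v\le n$, and $\gr^nA_U$ has order
$q_U$.}
\medskip

{\bf (C2)} {\it If $e=e_V/e_U$, then $\Ver(A_U^{(n)})\subset A_V^{(en)}$, and the
induced map $\gr^nA_U\to\gr^{en}A_V$ is injective.}
\medskip

{\bf (C3)} {\it If $V$ is normal of index $p$ in $U$ and $U^{(b)}\not\subset V$,
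where $b\in\N$, then $U$ acts trivially on $A_V^{(n)}/A_V^{(n+b)}$.}
\medskip

These conditions hold for $G=\Gal(E/K)$ if $K$ has residue field $\F_q$ and
$E/K$ is $p$-closed. Indeed, (C0) is clear. Let $L=E^U$. Since $E\supset L(p)$,
the reciprocity map identifies $A_U^{(v)}$, for $v>0$, with the group
$1+\mathfrak{m}_L^{\lceil v\rceil}$. It is Galois equivariant and turns the
transfer into the inclusion of fields, cf.\ \cite[Ch.\,XIII, \S4 and Ch.\,XV,
\S2]{Se}. This gives (C1) and (C2), and (C3) follows from the definition of the
lower ramification subgroups.

\subsection{The main result} \label{S1.4}

\begin{Thm} \label{T1.1}
Suppose that a filtered group $G$ satisfies {\rm (C0)--(C3)}. Then there are a
local field $K$ with residue field $\F_q$, a $p$-closed Galois extension $E/K$
and an isomorphism of filtered groups $G\simeq\Gal(E/K)$. Moreover:

{\rm a)} the valued field $E$ is unique up to a unique $G$-equivariant
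isomorphism;

{\rm b)} $K$ has characteristic $0$ iff the $\Z_p$-module $A_G^{(1)}$ is finitely
generated;

{\rm c)} if $A_G^{(1)}$ is finitely generated, or if $p=2$, then the assumption
{\rm (C3)} can be omitted.
\end{Thm}

\begin{Cor} \label{C1.2}
A filtered group $G$ is isomorphic to the absolute Galois group of a local field
with residue field $\F_q$ iff it satisfies {\rm (C1)--(C3)},
$G/G^{(0)}\simeq\widehat{\Z}$, and $\gr^0A_U$ has order $q_U-1$ for all $U$.
\end{Cor}

\begin{Cor} \label{C1.3}
The correspondence $K\mapsto\Gal(K(p)/K)$ is a bijection between the isomorphism
classes of local fields with residue field $\F_q$ and the isomorphism classes of
filtered pro-$p$-groups satisfying {\rm (C0)--(C3)}. Exactly one of these groups
is not finitely generated.
\end{Cor}

\begin{remark}
For example, for every prime $p$ the group $\Gamma_{\Q_p}$ is the only filtered
group as in Corollary \ref{C1.2} for which $q=p$ and $A_G^{(1)}$ is finitely
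generated of rank $1$. Note that we assume nothing about cohomological
dimension, duality, fundamental classes or roots of unity.
\end{remark}

\section{The module $\A$} \label{S2}

From now on $G$ is a filtered group satisfying (C0)--(C2). We also assume (C3) if
$p$ is odd and $A_G^{(1)}$ is not finitely generated. This condition will be used
only once, in the proof of Proposition \ref{P2.4}d).

\subsection{Valuations and differents} \label{S2.1}

By (C1), $A_U^{(1)}$ is a pro-$p$-group. For $x\in A_U^{(n)}\setminus A_U^{(n+1)}$,
$n\ge1$, set $w(x)=n/e_U$, and set $w(0)=\infty$. For $r>0$ let
$$A_U[r]=\{x\in A_U^{(1)}\mid w(x)\ge r\}=A_U^{(e_Ur)}.$$
Condition (C2) says that $\Ver:A_U^{(1)}\to A_V^{(1)}$ preserves $w$. In
particular, it is injective.

Call a character $\chi:U\to\Z/p$ \emph{ramified} if $\chi(U^{(0)})\ne0$. Its
\emph{break} is the largest $b$ with $\chi(U^{(b)})\neq0$; by (C1) this is an
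integer. For $V=\Ker\chi$ we have $e_V=pe_U$, $q_V=q_U$ and
\begin{equation} \label{E2.1}
\psi_{V/U}(v)=\max\{v,\ b+p(v-b)\},\qquad
N\bigl(A_V^{(\psi_{V/U}(v))}\bigr)=A_U^{(v)}\cap\Ker\chi .
\end{equation}

We need analogues of the different and of the lower numbering. Set
$$\delta_U=\int_0^\infty\Bigl(1-\frac1{m_U(s)}\Bigr)ds .$$
If $W$ is normal in $V$ and $g\in V/W$ is a non-trivial coset, let $i(g)$ be the
integral of $1/m_W(s)$ over the set of those $s\ge0$ for which $g$ meets
$G^{(s)}$. This number depends only on the cyclic group $\la g\ra$.

\begin{Lem} \label{L2.1}
{\rm a)} If $V\subset U$, then $N(A_V[r])=A_U[r+\delta_V-\delta_U]$ for all large
$r\in\R$.

{\rm b)} If $W$ is normal in $V$, then
$\delta_W-\delta_V=\sum_{g\in V/W,\,g\ne1}i(g)$.

{\rm c)} If $W$ is the kernel of a ramified character $V\to\Z/p$ with break $b$,
then $i(g)=b/e_W$ for all non-trivial $g\in V/W$.
\end{Lem}

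\begin{proof}
If $G^{(v)}\subset U$, then $\psi_U(v)=e_U(v-\delta_U)$. So for large $v$ the
groups $A_V[v-\delta_V]$ and $A_U[v-\delta_U]$ are both images of $G^{(v)}$. This
gives a). The number of cosets in $V/W$ which meet $G^{(s)}$ is $m_W(s)/m_V(s)$.
Hence both sides of b) equal $\int_0^\infty(1/m_V(s)-1/m_W(s))ds$. In c) define
$v$ by $\psi_V(v)=b$. Then $i(g)=\psi_W(v)/e_W$, and $\psi_W(v)=\psi_{W/V}(b)=b$.
\end{proof}

\subsection{Multiplication by $p$} \label{S2.2}

\begin{Lem} \label{L2.2}
Suppose that $U$ has a ramified character of order $p$ with break $b$. Then
$b\ge1$, and for $n\ge1$ we have:

{\rm a)} if $pn<b$, then $pA_U^{(n)}\subset A_U^{(pn)}$, and multiplication by $p$
induces a bijection $\gr^nA_U\to\gr^{pn}A_U$;

{\rm b)} if $pn=b$, then $pA_U^{(n)}+A_U^{(b+1)}$ has index $p$ in $A_U^{(b)}$;

{\rm c)} if $pn\ge b$, then $pA_U^{(n)}\subset A_U^{(n+s)}$, where
$s=\lceil(1-1/p)b\rceil$.
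\end{Lem}

\begin{proof}
Let $V$ be the kernel of the character. Then $p=N\circ\Ver$, and
$\Ver:\gr^nA_U\to\gr^{pn}A_V$ is bijective by (C1) and (C2). If $b=0$, then by
\eqref{E2.1} the map $N$ induces a surjection $\gr^{pn}A_V\to\gr^nA_U$. So
multiplication by $p$ is surjective on the non-trivial finite $p$-group
$\gr^nA_U$, which is impossible.

Thus $b\ge1$. By \eqref{E2.1}, the map $N:\gr^{pn}A_V\to\gr^{pn}A_U$ is surjective,
hence bijective, for $pn<b$, and its image has index $p$ for $pn=b$. For $pn\ge b$
we have $N(A_V^{(pn)})\subset A_U^{(n+(1-1/p)b)}$.
\end{proof}

Since there are no characters with break $0$, condition (C0) shows that the
pro-$p$-part of $A_U/A_U^{(1)}$ is isomorphic to $\Z_p$. Therefore
\begin{equation} \label{E2.2}
\text{the pro-$p$-part of $A_U$ is isomorphic to } A_U^{(1)}\oplus\Z_p .
\end{equation}
In particular, every $U$ has ramified characters of order $p$, and by Lemma
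\ref{L2.2} the groups $\gr^nA_U$, $n\ge1$, are killed by $p$.

\begin{Prop} \label{P2.3}
The group $G$ has one of the following two types.

{\rm Type $p$:} no $A_U^{(1)}$ is finitely generated, $w(px)=p\,w(x)$ for all $U$
and all $x\in A_U^{(1)}$, and the breaks of all ramified characters of order $p$
are prime to $p$.

{\rm Type $0$:} all $A_U^{(1)}$ are finitely generated, and there is $\eps>0$ such
that, for every $U$ and all large $r$, multiplication by $p$ is a bijection
$A_U[r]\to A_U[r+\eps]$.
\end{Prop}

\begin{proof}
Suppose that the breaks of the characters $U\to\Z/p$ are unbounded. Then Lemma
\ref{L2.2}a) applies to all $n$. Hence $w(px)=p\,w(x)$ on $A_U^{(1)}$, and no break
is divisible by $p$. The identity $w(px)=p\,w(x)$ makes the indices
$[A_U^{(n)}:pA_U^{(n)}]$ unbounded, so it is incompatible with finite generation.
If the breaks are bounded, then $pA_U^{(1)}$ is open in $A_U^{(1)}$ by
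\eqref{E2.2}, and $A_U^{(1)}$ is finitely generated. Both the identity and finite
generation pass from $V$ to $U\supset V$, because the transfer preserves $w$. So
the same alternative holds for all $U$.

Suppose that all $A_U^{(1)}$ are finitely generated. For a given $V$, let $d$ be
the rank of $A_V^{(1)}$, let $b$ be the largest break, and let
$s=\lceil(1-1/p)b\rceil$. For large $n$ the module $A_V^{(n)}$ is free of rank $d$,
so $p^d\ge q_V^s$ by Lemma \ref{L2.2}c). Now consider the filtration induced on
$A_V^{(1)}/pA_V^{(1)}$. Its $n$-th graded piece vanishes if $n>b$. By Lemma
\ref{L2.2} it also vanishes if $p\mid n$ and $n<b$, and it has order at most $p$
if $p\mid n$ and $n=b$. There are $s$ remaining values of $n$. Hence
\begin{equation} \label{E2.3}
p^d=q_V^s\qquad\text{or}\qquad p^d=p\,q_V^s .
\end{equation}

Given $U$, take for $V$ the subgroup of index $p$ in $U$ which contains $U^{(0)}$.
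Then $q_V=q_U^p$ and $N:A_V^{(n)}\to A_U^{(n)}$ is surjective. So the image of
$\Tr_{U/V}$ on $\gr^nA_V$ has order $q_U$, and this forces $\gr^nA_V$ to be a free
$\F_p[U/V]$-module. Therefore $A_V^{(n)}$ is cohomologically trivial. For large
$n$ it has no torsion, so $A_V^{(n)}/p$ is free over $\F_p[U/V]$, cf.\
\cite[Ch.\,IX, \S4]{Se}. Thus $p\mid d$, and the second case of \eqref{E2.3} is
excluded. It follows that $pA_V^{(n)}=A_V^{(n+s)}$ for large $n$.

Put $\eps=s/e_V$. Then $w(px)=w(x)+\eps$ for $x\in A_V^{(1)}$ with large $w(x)$,
and hence for such $x\in A_U^{(1)}$. So $p$ is injective on the deep graded pieces
of $A_U^{(1)}$, and therefore bijective. Finally, comparing $U$ and $U'$ with
$U\cap U'$ we see that $\eps$ does not depend on $U$.
\end{proof}

\subsection{Construction of $\A$} \label{S2.3}

By a \emph{valuation} on an abelian group we mean a function $w$ with values in
$\R\cup\{\infty\}$ such that $w(x-y)\ge\min\{w(x),w(y)\}$, and $w(x)=\infty$ iff
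$x=0$.

\begin{Prop} \label{P2.4}
There is a discrete $G$-module $\A$ with a $G$-invariant valuation $w$ which has
the following properties. Here $\A[r]=\{x\mid w(x)\ge r\}$ for $r\in\R$, and
$\A_U$, $\A_U[r]$ denote the $U$-invariants in $\A$, $\A[r]$.

{\rm a)} $\A_U$ is complete, $w(\A_U\setminus0)=e_U^{-1}\Z$, and all graded pieces
of $\A_U$ have order $q_U$.

{\rm b)} $\Tr_{U/V}(\A_V[r])=\A_U[r+\delta_V-\delta_U]$ for $V\subset U$ and all
$r\in\R$.

{\rm c)} In type $0$, $\A$ is a $\Q_p$-vector space, $w(ax)=w(x)+\eps v_p(a)$ for
$a\in\Q_p$, and $\dim\A_U=\operatorname{rank}A_U^{(1)}=[G:U]\dim\A_G$. In type
$p$, we have $p\A=0$.

{\rm d)} In type $p$, let $W$ be the kernel of a ramified character $V\to\Z/p$,
and let $g$ generate $V/W$. Then $w((g-1)x)\ge w(x)+i(g)$ for $x\in\A_W$. Every
$u\in\A_W$ with $\Tr_{V/W}u=0$ has the form $(g-1)y$, where $y\in\A_W$ and
$w(y)\ge w(u)-i(g)$.
\end{Prop}

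\begin{proof}
We first define groups $\A_U$, and check at the end that they are the invariants
of their union.

In type $0$ set $\A_U=A_U^{(1)}\otimes_{\Z_p}\Q_p$. For large $r$ the group
$A_U[r]$ is a lattice in $\A_U$, and we extend $w$ from this lattice by
$w(p^{-1}x)=w(x)-\eps$. Then a) holds, and c) follows from
$p^{\dim\A_U}=q_U^{e_U\eps}=q^{[G:U]\eps}$.

In type $p$ fix a non-principal ultrafilter $\mathfrak U$ on $\N$. Consider the
sequences $x=(x_n)$ in $A_U^{(1)}$ such that $w(x_n)-n$ is bounded from below, and
put $w(x)=\lim_{\mathfrak U}(w(x_n)-n)$. Let $\A_U$ be the group of these
sequences modulo those with $w(x)=\infty$. Its graded pieces are ultraproducts
of groups of order $q_U$, so they have order $q_U$. An element with $w(x)\ge r$
has a representative with $w(x_n)\ge n+r$ for all $n$. Using such
representatives one can sum a series whose terms tend to $0$ componentwise, so
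$\A_U$ is complete. The identity $w(px_n)=p\,w(x_n)$ gives $p\A_U=0$.

In both cases the transfers induce embeddings $\A_U\subset\A_V$ which preserve
$w$. Let $\A$ be the union of all $\A_U$, with $G$ acting by conjugation. Property
b) follows from Lemma \ref{L2.1}a).

Let us prove d). Let $b$ be the break, $D=g-1$, and let $\gr^j$ be the graded
piece of $\A_W$ at $j/e_W$. We have $D^{p-1}=\Tr_{V/W}$ on $\A_W$, and
$\delta_W-\delta_V=(p-1)b/e_W$ by Lemma \ref{L2.1}. The operator $D$ raises $w$ by
at least $b/e_W=i(g)$. For odd $p$ this follows from (C3), and for $p=2$ it
follows from b). By a) and b), the map $D^{p-1}:\gr^j\to\gr^{j+(p-1)b}$ is
bijective if $j\equiv b\bmod p$. All $\gr^j$ have the same order, so
$D:\gr^j\to\gr^{j+b}$ is bijective for $j\equiv b,2b,\dots,(p-1)b\bmod p$. Since
$p\nmid b$, we obtain:
\begin{equation} \label{E2.4}
D:\gr^j\To\gr^{j+b}\ \text{ is bijective for all $j$ prime to $p$.}
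\end{equation}
If $u\ne0$ has trace zero, then $e_Ww(u)\not\equiv b\bmod p$. By \eqref{E2.4} the
leading term of $u$ lies in the image of $D$, and d) follows by successive
approximations.

It remains to prove that the $V$-invariants of $\A_W$ lie in $\A_V$ if $W$ is
normal in $V$. An invariant $x$ satisfies $[V:W]x=\Tr_{V/W}x\in\A_V$, and this
settles type $0$. In type $p$ we apply the same argument to the trace from a
Sylow $p$-subgroup of $V/W$. By induction on the order we are then reduced to the
case $[V:W]=p$. Here it is enough to show that the leading term of an invariant
comes from $\A_V$. In the ramified case this follows from \eqref{E2.4}. In the
unramified case b) shows, as in the proof of Proposition \ref{P2.3}, that the
graded pieces of $\A_W$ are free over $\F_p[V/W]$. So their invariants are traces.
\end{proof}

\subsection{Homotheties} \label{S2.4}

Call an additive endomorphism $\varphi$ of $\A$ \emph{bounded} if there is
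$c\ge0$ such that $w(\varphi x)\ge w(x)-c$ for all $x$. Let $R_U$ be the ring of
bounded endomorphisms which commute with $U$, and let $R=\bigcup_UR_U$.

\begin{definition}
A \emph{homothety} of degree $a\in\R$ is an element $\theta$ of the centre of $R$
such that $w(\theta x)=w(x)+a$ for all $x\in\A$.
\end{definition}

The main step of the proof is the following statement. It will be proved in
Sect.\,\ref{S4} for type $p$ and in Sect.\,\ref{S5} for type $0$.

\begin{Prop} \label{P2.5}
For any $U$ and any non-zero $x_0,y_0\in\A_U$ there is a homothety
$\theta\in R_U$ such that $\theta x_0=y_0$.
\end{Prop}

{\bf Notation.} If $W$ is normal in $V$, we write
$$H^j(V/W,r)=H^j(V/W,\A_W[r]).$$
For $r'\le r$ there are transition maps $H^j(V/W,r)\to H^j(V/W,r')$. We say that
a family of groups $H(r)$ with such maps has \emph{width at most $c$} if all maps
$H(r)\to H(r-c)$ are zero. This property passes to subquotients, and the bounds
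add in extensions. If $V/W$ is cyclic, then Proposition \ref{P2.4}b) gives
\begin{equation} \label{E2.5}
H^2(V/W,r)\simeq\widehat H^0(V/W,\A_W[r])=\A_V[r]/\A_V[r+\delta_W-\delta_V].
\end{equation}

\section{Proof of Theorem \ref{T1.1}} \label{S3}

In this section we deduce the results of Sect.\,\ref{S1.4} from Proposition
\ref{P2.5}.

\subsection{The field} \label{S3.1}

Fix $x_0\in\A_G$ with $w(x_0)=0$. Every non-zero element of $\A$ has the form
$\theta x_0$ with a homothety $\theta$. If $\varphi\in R$ kills $x_0$, then
$\varphi\theta x_0=\theta\varphi x_0=0$, so $\varphi=0$. Therefore
\begin{equation} \label{E3.1}
R\To\A,\qquad\varphi\mapsto\varphi x_0,
\end{equation}
is bijective, and every non-zero element of $R$ is a homothety. In particular,
$R$ is commutative. If $\theta\ne0$, there is $\theta'$ with
$\theta'\theta x_0=x_0$, and then $\theta'\theta=1$. So $R$ is a field, and the
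degree is a valuation of this field.

Set $E=R$. The group $G$ acts on $E$ by conjugation, and \eqref{E3.1} is
$G$-equivariant and preserves valuations. By Proposition \ref{P2.4}a), the field
$K_U=E^U$ is complete, with value group $e_U^{-1}\Z$ and residue field of order
$q_U$. Thus $K=K_G$ is a local field with residue field $\F_q$. If $W$ is normal
in $G$, then $K_W/K$ is a finite Galois extension whose group is a quotient of
$G/W$. Its degree is $e_Wf_W=[G:W]$. Hence $G=\Gal(E/K)$.

By Proposition \ref{P2.4}c), the characteristic of $K$ is equal to the type of
$G$. This gives assertion b) of the theorem.

\subsection{The filtration} \label{S3.2}

We must compare the given filtration on $G$ with the ramification filtration.
They give the same numbers $e_U$, so they have the same subgroup $G^{(0)}$. Fix a
normal subgroup $W$ and set $\Gamma=G/W$. For $g\in\Gamma$, $g\ne1$, let
$i'(g)$ be the analogue of $i(g)$ for the ramification filtration. Thus
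$e_Wi'(g)$ is the lower ramification number of $g$ if $g$ belongs to the inertia
subgroup, and $i'(g)=0$ otherwise.

Let $U\supset W$. By the formulas for the trace of an ideal and for the
different, \cite[Ch.\,III, Prop.\,7 and Ch.\,IV, Prop.\,4]{Se}, the trace maps
the elements of valuation $\ge r$ in $K_W$ onto the elements of valuation
$\ge r+\sum i'(g)$ in $K_U$, for every real $r$. Here the sum is over the
non-trivial $g\in U/W$. Comparing this with Proposition \ref{P2.4}b) and Lemma
\ref{L2.1}b) we obtain
$$\sum_{g\in U/W,\,g\ne1}i'(g)=\sum_{g\in U/W,\,g\ne1}i(g).$$
Both $i(g)$ and $i'(g)$ depend only on $\la g\ra$. Taking $U/W=\la g\ra$ and using
induction on the order of $g$, we get $i=i'$.

The function $i$ determines the images $\Gamma^{(v)}$ of $G^{(v)}$ for $v>0$.
Indeed, let $\mu(v)=\int_0^v|\Gamma^{(s)}|^{-1}ds$. Then a non-trivial $g$ belongs
to $\Gamma^{(v)}$ iff $i(g)\ge\mu(v)$, and the function inverse to $\mu$ is
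$$t\mapsto\int_0^t\bigl(1+\#\{g\ne1\mid i(g)\ge u\}\bigr)\,du .$$
So the two filtrations coincide.

\subsection{End of the proof} \label{S3.3}

The surjection $\Gamma_{K_U}^{ab}\to A_U$ maps each ramification subgroup onto the
corresponding subgroup $A_U^{(n)}$. For $n\ge1$ the graded pieces on both sides
have order $q_U$, so the map is injective on the wild inertia. By \eqref{E2.2} it
is then bijective on the pro-$p$-parts. Hence $E$ contains all cyclic extensions
of degree $p$ of all the fields $K_U$. Any cyclic extension of degree $p$ of $E$
descends to some $K_U$, so $E/K$ is $p$-closed. This proves the existence
statement, together with assertion c).

To prove a), suppose that $G=\Gal(E'/K')$ is any realisation of $G$ as in the
theorem. The reciprocity maps make $\A$ a one-dimensional vector space over $E'$.
In characteristic $0$ this is because the logarithm identifies $\A$ with $E'$. In
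characteristic $p$ an element $a\in E'$ sends a sequence of units $(1+z_n)$ to
$(1+az_n)$; this is additive on $\A$, since the valuations of the products
$z_nz_n'$ are at least $2n-O(1)$. We obtain a $G$-equivariant embedding of valued
fields $E'\to R$. It is surjective because \eqref{E3.1} is injective and
$E'x_0=\A$. Reciprocity maps are compatible with isomorphisms of local fields, so
every $G$-equivariant isomorphism between two realisations commutes with their
identifications with $R$. Theorem \ref{T1.1} is proved.
\medskip

Under the assumptions of Corollary \ref{C1.2} the whole map
$\Gamma_{K_U}^{ab}\to A_U$ is bijective. So $E$ has no non-trivial abelian
extensions. As $\Gamma_K$ is prosolvable, $E=K^{sep}$. The converse is local class
field theory. In Corollary \ref{C1.3} the extension $E/K$ is a $p$-closed
$p$-extension, so $E=K(p)$. The group $\Gal(K(p)/K)$ is finitely generated unless
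$K\simeq\F_q((t))$. Both corollaries are proved.

\section{Characteristic $p$} \label{S4}

In this section $G$ has type $p$.

\subsection{Inflation} \label{S4.1}

Let $W$ be normal in $V$. Suppose that $\Gamma=V/W$ is an elementary abelian
$p$-group and that $V^{(0)}$ maps onto $\Gamma$. Let $\tau\in\Gamma$, $\tau\ne1$,
and let $W'\subset V$ be the preimage of $\la\tau\ra$. Consider the inflation
maps $H^j(V/W',r)\to H^j(V/W,r)$.

\begin{Lem} \label{L4.1}
{\rm a)} For $j=1$ these maps are injective, and their cokernels have width at
most $i(\tau)$.

{\rm b)} For $j=2$ the cokernels have width at most $p\,i(\tau)$, and the kernels
have width at most $\kappa=i(\tau)-\min_{g\ne1}i(g)$.
\end{Lem}

\begin{proof}
By Proposition \ref{P2.4}d), $H^1(W'/W,r)$ has width at most $i(\tau)$. By
\eqref{E2.5}, $H^2(W'/W,r)$ has width at most $(p-1)i(\tau)$. The
Hochschild--Serre spectral sequence now gives a). For $j=2$ it shows that the
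cokernel is an extension of a subgroup of $H^2(W'/W,r)$ by a subquotient of
$H^1(V/W',H^1(W'/W,r))$. This gives the first part of b).

Let $z$ be a normalised $2$-cocycle of $V/W'$ with values in $\A_{W'}[r]$. Suppose
that its inflation is $du$, where $u$ is a $1$-cochain of $\Gamma$ with values in
$\A_W[r]$. The restriction of $u$ to $\la\tau\ra$ is a cocycle, so
$u(\tau)=(\tau-1)y$ with $y\in\A_W[r-i(\tau)]$. By Proposition \ref{P2.4}d), the
cochain $u'=u-dy$ takes values in $\A_W[r-\kappa]$. It vanishes on $\la\tau\ra$,
and the relations $du'(g,\tau)=du'(\tau,g)=0$ give $u'(g\tau)=u'(g)=\tau u'(g)$.
So $u'$ is a cochain of $V/W'$ with values in $\A_{W'}[r-\kappa]$, and $z=du'$.
\end{proof}

\subsection{The pairing with characters} \label{S4.2}

Fix $U$. For a ramified character $\chi:U\to\Z/p$ let $\rho(\chi)$ be the largest
$s$ with $\chi(U\cap G^{(s)})\ne0$. Suppose we are given real numbers
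$B>\Lambda>0$, a finite subspace $Y\subset\Hom(U,\Z/p)$ and a subgroup
$V\subset U$ such that:
\smallskip

-- all non-zero $\chi\in Y$ are ramified, and $B-\Lambda<\rho(\chi)\le B$;

-- there is $\chi_0\in Y$ with $\rho(\chi_0)=B$;

-- $G^{(B-\Lambda)}\subset V$ and $B>2\Lambda+\delta_V$.
\smallskip

For a subspace $Z\subset Y$ let $V_Z$ be the common kernel of $Z$ on $V$. The
restriction of $Y$ to $G^{(B-\Lambda)}$ is injective. So $V/V_Z$ is dual to $Z$,
and $V^{(0)}$ maps onto it.

Put $j=1$ if $p=2$, and $j=2$ if $p$ is odd. For $\chi\in Y$ let
$\hat\chi\in H^j(V/V_Y,\F_p)$ be $\chi$ itself if $p=2$, and the Bockstein of
$\chi$ if $p$ is odd. We obtain a biadditive pairing
$$Y\times\A_V[r]\To H^j(V/V_Y,r),\qquad\la\chi,x\ra_r=\hat\chi\cup x .$$
For $\chi\ne0$ set $\lambda(\chi)=(B-\rho(\chi))/2$ if $p=2$, and
$\lambda(\chi)=B-\rho(\chi)$ if $p$ is odd. Set also
$$\ell_V(\chi)=\Bigl(1-\frac1p\Bigr)(B-\delta_V)-\lambda(\chi),\qquad
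h=\Bigl(\frac34-\frac1p\Bigr)B+\Lambda .$$

\begin{Prop} \label{P4.2}
Let $\chi,\chi'\in Y$ be non-zero and let $x\in\A_V[r]$.

{\rm a)} $\la\chi,x\ra_r=0$ iff $w(x)\ge r+\ell_V(\chi)$.

{\rm b)} If $w(x)\ge r+h$, then $\la\chi',x\ra_r=\la\chi,y\ra_r$ for some
$y\in\A_V[r]$.
\end{Prop}

\begin{proof}
For $\chi\in Z\subset Y$ denote by $\la\chi,x\ra^Z_r$ the analogous class in
$H^j(V/V_Z,r)$. These classes are compatible with inflation. Put
$$a(\chi)=\rho(\chi)-\delta_V=\int_0^{\rho(\chi)}\frac{ds}{m_V(s)}\,.$$

If $Z=\F_p\chi$, then $i(g)=a(\chi)/p$ for the non-trivial $g\in V/V_Z$. By the
periodicity of the cohomology of a cyclic group, $x\mapsto\la\chi,x\ra_r^Z$
induces an isomorphism
\begin{equation} \label{E4.1}
\A_V[r]/\A_V[r+(1-1/p)a(\chi)]\simeq H^j(V/V_Z,r).
\end{equation}
(For $p=2$ the period is $1$, because $2\A=0$.)

Suppose $\dim Z=2$, and let $a\le b$ be the smallest and the largest value of
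$a(\cdot)$ on $Z\setminus0$. The image of $V\cap G^{(s)}$ in $V/V_Z$ has order $p^2$
for $s\le a+\delta_V$, and order $p$ for $a+\delta_V<s\le b+\delta_V$. So the
values of $i$ on $V/V_Z$ are
\begin{equation} \label{E4.2}
\alpha=a/p^2\qquad\text{and}\qquad\alpha+(b-a)/p .
\end{equation}

Let us prove b). We can assume that $\chi$ and $\chi'$ span a space $Z$ of
dimension $2$. Let $\tau$ generate the kernel of $\chi$ on $V/V_Z$. By
\eqref{E4.2} we have $i(\tau)\le B/p^2+\Lambda/p$. Hence $i(\tau)\le h$ if $p=2$,
and $p\,i(\tau)\le h$ if $p$ is odd. The class $\la\chi',x\ra_r^Z$ comes from
$H^j(V/V_Z,r+h)$. By Lemma \ref{L4.1} it is inflated from the quotient by
$\la\tau\ra$, and \eqref{E4.1} gives $y$.

For $p=2$, statement a) follows from \eqref{E4.1} and the injectivity of
inflation. For odd $p$ we prove it in three steps.
\smallskip

{\it Step 1: the case $\rho(\chi)=B$.} Here $\ell_V(\chi)=(1-1/p)a(\chi)$. By
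\eqref{E4.1} it is enough to show that inflation from $\F_p\chi$ to any
$Z\ni\chi$ is injective. Suppose $\dim Z\ge2$. Let $Z_0\subset Z$ be the subspace
which consists of $0$ and the characters with minimal $\rho$. The function $i$
takes its minimal value at every element of $V/V_Z$ which is not killed by $Z_0$.
We have $Z_0\not\subset\F_p\chi$, since otherwise the minimum of $\rho$ would be
$B$, and then $Z_0=Z$. So there is $\tau\ne1$ with $\chi(\tau)=0$ and with minimal
$i(\tau)$. By Lemma \ref{L4.1}b), inflation from the quotient by $\la\tau\ra$ is
injective. We conclude by induction on $\dim Z$.
\smallskip

{\it Step 2: the case $\rho(\chi)<B$, for the space $Z=\F_p\chi+\F_p\chi_0$.}
Here $a=a(\chi)$, $b=a(\chi_0)$ and $\ell_V(\chi)=a-b/p$. The assumption
$B>2\Lambda+\delta_V$ gives $2a>b$, and therefore
\begin{equation} \label{E4.3}
\ell_V(\chi)>a/p=p\alpha .
\end{equation}
Let $\sigma$ and $\tau$ generate the kernels of $\chi_0$ and $\chi$ on $V/V_Z$.
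Then $i(\sigma)=\alpha$ and $i(\tau)=\alpha+(b-a)/p$. If $\la\chi,x\ra_r^Z=0$, then
Lemma \ref{L4.1}b) and \eqref{E4.1} give
$$w(x)\ge r-(b-a)/p+(1-1/p)a=r+\ell_V(\chi).$$

Conversely, suppose $w(x)\ge r+\ell_V(\chi)$. Write $D_g=g-1$ and
$N_g=1+g+\dots+g^{p-1}$. We compute the cohomology of
$\la\sigma\ra\times\la\tau\ra$ with the tensor product of the two periodic
resolutions. Our class is represented, up to a unit, by the cocycle $(x,0,0)$.
The coboundaries are the triples
$$(N_\sigma u,\ D_\sigma u_1-D_\tau u,\ N_\tau u_1),\qquad u,u_1\in\A_{V_Z}[r].$$
By Proposition \ref{P2.4}b) there are $u,u'\in\A_{V_Z}$ with
$N_\sigma u=N_\sigma u'=x$ such that
$$w(u)\ge w(x)-(p-1)\alpha,\qquad D_\tau u'=0,\qquad w(u')\ge w(x)-(1-1/p)a .$$
By Proposition \ref{P2.4}d), $u-u'=D_\sigma z$, where
$w(z)\ge w(x)-(1-1/p)a-\alpha$. Put $u_1=D_\tau z$. Then $D_\sigma u_1=D_\tau u$,
$N_\tau u_1=0$ and
$$w(u_1)\ge w(z)+i(\tau)\ge w(x)-\ell_V(\chi)\ge r .$$
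Also $w(u)\ge r$ by \eqref{E4.3}. So $\la\chi,x\ra_r^Z=0$.
\smallskip

{\it Step 3: from $Z$ to $Y$.} Keep the notation of Step 2, and suppose that
$w(x)<r+\ell_V(\chi)$. We must show that $\la\chi,x\ra_r\ne0$. It is enough to do
this after decreasing $r$, so by \eqref{E4.3} we can assume that
$p\alpha\le w(x)-r<\ell_V(\chi)$. Apply Lemma \ref{L4.1}b) to $\sigma$. It gives
$\la\chi,x\ra_r^Z=\la\chi_0,y\ra_r^Z$ for some $y$. This class is non-zero by
Step 2, and its inflation to $V/V_Y$ is non-zero by Step 1.
\end{proof}

Apply Proposition \ref{P4.2}a) to the images of a class at all levels $r'\le r$.
We obtain the implication
\begin{equation} \label{E4.4}
\la\chi',x\ra_r=\la\chi,y\ra_r\ne0\quad\Longrightarrow\quad
w(y)=w(x)+\lambda(\chi')-\lambda(\chi).
\end{equation}

\subsection{Choice of characters} \label{S4.3}

Let $U$, $x_0$, $y_0$ be as in Proposition \ref{P2.5}, and let
$c_0=\max\{|w(x_0)|,|w(y_0)|\}$. For each integer $k>c_0+\delta_U$ we make the
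following choices.

Take an integer $m>e_U(k+c_0)+1$ and put $\Lambda=pm/e_U$. Take an integer $n_0$
prime to $p$, so large that $B=n_0/e_U+\delta_U$ satisfies $B\ge8(k+\Lambda)$ and
$G^{(B-\Lambda)}\subset U$.

If $p\nmid n$, then $\gr^nA_U$ embeds into $A_U/(pA_U+A_U^{(n+1)})$. This follows
from \eqref{E2.2} and the identity $w(px)=p\,w(x)$. So there is a space $Y_n$ of
characters, of order $q_U$, whose non-zero elements all have break $n$. Let $Y$
be the sum of the spaces $Y_n$ over the integers $n$ prime to $p$ with
$n_0-pm<n\le n_0$. Then $|Y|=q_U^{(p-1)m}$, and the assumptions of
Sect.\,\ref{S4.2} hold for $V=U$. They hold for any given $V\subset U$ if $k$ is
large enough.

Put $\Lambda_0=\Lambda/2$ if $p=2$, and $\Lambda_0=\Lambda$ if $p$ is odd. Then
$0\le\lambda(\chi)\le\Lambda_0$. Finally, put $r=k+\Lambda_0-(1-1/p)B$. For all
non-zero $\chi\in Y$ we have
\begin{equation} \label{E4.5}
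r+h\le-k,\qquad k-\delta_V\le r+\ell_V(\chi)\le k+\Lambda_0 .
\end{equation}

\begin{Lem} \label{L4.3}
There are non-zero $\chi_k,\chi_k'\in Y$ such that
$\la\chi_k',x_0\ra_r=\la\chi_k,y_0\ra_r\ne0$ in $H^j(U/U_Y,r)$.
\end{Lem}

\begin{proof}
Let $\chi\in Y$ be non-zero. By \eqref{E4.5} and Proposition \ref{P4.2}, the
classes $\la\chi,x_0\ra_r$ and $\la\chi,y_0\ra_r$ are non-zero and have the form
$\la\chi_0,y\ra_r$. By \eqref{E4.4}, here $w(y)\ge-c_0$. So the homomorphism
$$Y\times Y\To H^j(U/U_Y,r),\qquad
(\chi',\chi)\mapsto\la\chi',x_0\ra_r-\la\chi,y_0\ra_r,$$
takes values in a quotient of $\A_U[-c_0]/\A_U[k+\Lambda_0]$. This group has order
at most $q_U^{e_U(k+c_0+\Lambda_0)+1}$, which is less than $q_U^{m+e_U\Lambda_0}$.
The number $m+e_U\Lambda_0$ equals $2m$ for $p=2$ and $(p+1)m$ for odd $p$. In both
cases it is at most $2(p-1)m$. Hence the kernel contains a non-zero pair. By the
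non-vanishing noted above, both members of this pair are non-zero.
\end{proof}

By \eqref{E4.4}, we have $\lambda(\chi_k')-\lambda(\chi_k)=w(y_0)-w(x_0)$. Denote
this number, which does not depend on $k$, by $a_0$.

\subsection{Proof of Proposition \ref{P2.5} in type $p$} \label{S4.4}

Let $x\in\A$. Choose $V$ normal in $U$ such that $x\in\A_V$. For all large $k$,
Proposition \ref{P4.2} and \eqref{E4.5} give an element $\theta_k(x)\in\A_V$ such
that
\begin{equation} \label{E4.6}
\la\chi_k',x\ra_r=\la\chi_k,\theta_k(x)\ra_r\quad\text{in }H^j(V/V_Y,r).
\end{equation}
(Recall that $Y$ and $r$ depend on $k$.) Any two solutions are congruent modulo
$\A_V[k-\delta_V]$. For $x=0$ we take $\theta_k(x)=0$. If $x\ne0$ and $k$ is large,
then the class \eqref{E4.6} is non-zero, so $w(\theta_k(x))=w(x)+a_0$ by
\eqref{E4.4}. The elements of $\A_V$ with a given valuation form a compact set.
Therefore we can define
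$$\theta x=\lim\nolimits_{\mathfrak U}\theta_k(x),$$
and $w(\theta x)=w(x)+a_0$. A solution of \eqref{E4.6} for $V$ remains a solution
for a smaller subgroup, so $\theta x$ does not depend on $V$. The uniqueness of
solutions modulo $\A_V[k-\delta_V]$ shows that $\theta$ is additive and, by Lemma
\ref{L4.3}, that $\theta x_0=y_0$.

It remains to prove that $\theta$ commutes with $\varphi$, where $\varphi$ is
either an element of $R$ or an element of $U$. Given $x$, choose $V$ as above. In
the first case take it so small that $\varphi\in R_V$. There is $c\ge0$,
independent of $k$, such that $\varphi$ maps $\A_{V_Y}[r]$ to $\A_{V_Y}[r-c]$. This
map commutes with $V/V_Y$; for $\varphi\in U$ the reason is that
$[U,V]\subset V_Y$. Applying $\varphi$ to \eqref{E4.6} we get
$$\la\chi_k,\varphi\theta_k(x)\ra_{r-c}=\la\chi_k',\varphi x\ra_{r-c}
=\la\chi_k,\theta_k(\varphi x)\ra_{r-c}.$$
By Proposition \ref{P4.2}a),
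$w(\varphi\theta_k(x)-\theta_k(\varphi x))\ge k-\delta_V-c$. Since $\varphi$ is
continuous, in the limit we obtain $\varphi\theta x=\theta\varphi x$. \qed

\section{Mixed characteristic} \label{S5}

In this section $G$ has type $0$. Condition (C3) is not assumed.

\subsection{Cohomology and the different} \label{S5.1}

For a field, a bound of the following kind is obtained by multiplying cochains by
an element of trace $1$, cf.\ \cite[\S3]{Ta}. We use a linear section of the trace
instead.

\begin{Lem} \label{L5.1}
Let $W$ be normal in $V$ and $\delta=\delta_W-\delta_V$. Then for $j=1,2$ the family
$H^j(V/W,r)$ has width at most $jp\delta$.
\end{Lem}

\begin{proof}
Suppose first that $V/W=\la g\ra$ has order $p$. For $j=2$ use \eqref{E2.5}. Let
$j=1$. The cohomology is killed by $p$, and the inclusion
$\A_W[r]\subset\A_W[r-\eps]$ is multiplication by $p$ followed by an isomorphism. So
the width is at most $\eps$, and we can assume that $p\delta<\eps$.

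The normed $\Q_p$-space $\A_V$ has an orthogonal basis. Lifting it by Proposition
\ref{P2.4}b), we obtain a linear section $S:\A_V\to\A_W$ of the trace such that
$w(Sx)\ge w(x)-\delta$. Let $D=g-1$. For $x_0,\dots,x_{p-1}\in\A_V$, not all zero,
put
$$u=\sum_{l=0}^{p-1}D^lSx_l,\qquad\mu=\min_lw(x_l).$$
Modulo $p\Z[g]$ we have $D^{p-1}\equiv\Tr_{V/W}$ and $D^p\equiv0$. Applying
$D^{p-1-l}$ to $u$ we therefore get
$$w(x_l)\ge\min\Bigl\{w(u),\ \ \mu-\delta+\eps,\ \ \min_{l'<l}w(x_{l'})-\delta\Bigr\}.$$
By induction, $w(x_l)\ge\min\{w(u),\mu-\delta+\eps\}-l\delta$. Since $\eps>p\delta$,
this gives $\mu\ge w(u)-(p-1)\delta$. In particular, the map $(x_l)\mapsto u$ is
injective. It is then bijective, because $\dim\A_W=p\dim\A_V$. The trace of $u$ is
$x_0$. If it vanishes, then $u=Dy$ with $y=\sum_{l\ge1}D^{l-1}Sx_l$, and
$w(y)\ge w(u)-p\delta$. This proves the lemma for groups of order $p$.

If $V/W$ is a $p$-group, choose a central subgroup $W'/W$ of order $p$. Put
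$\delta_1=\delta_W-\delta_{W'}$ and $\delta_2=\delta_{W'}-\delta_V$. By induction and
the Hochschild--Serre spectral sequence, the width is at most
$p\delta_2+p\delta_1$ for $j=1$, and at most $2p\delta_2+p\delta_1+\delta_1$ for
$j=2$. In the general case restriction to a Sylow $p$-subgroup is injective, and
it does not increase $\delta$.
\end{proof}

\subsection{The pairing with characters} \label{S5.2}

Let $\chi:V\to\Q_p$ be a character and $x\in\A_V$. The cocycle $g\mapsto\chi(g)x$
defines a class in $H^1(V,\A/\A[r])$. Denote its image under the connecting map by
$$\la\chi,x\ra_r\in H^2(V,\A[r]).$$
This pairing is biadditive, and $\la a\chi,x\ra_r=\la\chi,ax\ra_r$ for $a\in\Q_p$.
It is compatible with the transition maps, with restriction to open subgroups and
with conjugation. Call $\chi$ \emph{ramified} if $\chi(V^{(1)})\ne0$. By (C1) we
then have $\chi(V\cap G^{(s)})\ne0$ for all $s$. So $\chi$ remains ramified on all
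open subgroups.

\begin{Prop} \label{P5.2}
If $\chi$ is ramified, then there is $c=c(\chi,V)\in\R$ such that:

{\rm a)} $\la\chi,x\ra_r=0$ if $w(x)>r+c$, and $\la\chi,x\ra_r\ne0$ if $w(x)<r+c$;

{\rm b)} every class in the image of $H^2(V,\A[r+1])\to H^2(V,\A[r])$ has the form
$\la\chi,y\ra_r$ with $y\in\A_V$.
\end{Prop}

\begin{proof}
After rescaling we can assume that $\chi(V)=\Z_p$. Put $V_n=\chi^{-1}(p^n\Z_p)$ and
$c_n=\delta_{V_n}-\delta_V-n\eps$. Since $\chi$ is ramified,
$1/m_{V_n}(s)=O(p^{-n})$ uniformly on every bounded interval. By Proposition
\ref{P2.3} there is $s_0$ such that for $s\ge s_0$ we have $G^{(s)}\subset V$ and
$\chi(G^{(s+\eps)})=p\chi(G^{(s)})$. For these $s$, $m_{V_{n+1}}(s+\eps)=m_{V_n}(s)$.
Hence
$$c_{n+1}-c_n=\int_0^{s_0}\frac{ds}{m_{V_n}(s)}
-\int_0^{s_0+\eps}\frac{ds}{m_{V_{n+1}}(s)}=O(p^{-n}),$$
and the numbers $c_n$ converge. Let $c$ be their limit.

Let $\partial:H^1(V/V_n,\Q_p/\Z_p)\to H^2(V/V_n,\Z_p)$ be the connecting map. By
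\eqref{E2.5}, the rule $x\mapsto p^nx\cup\partial(p^{-n}\chi)$ defines an isomorphism
$$\iota_n:\A_V[r-n\eps]/\A_V[r+c_n]\To H^2(V/V_n,r).$$
The maps $\iota_n$ are compatible with inflation, and $\iota_n(x)$ inflates to
$\la\chi,x\ra_r$. This gives the first part of a).

Let $W$ be normal in $V$, and put $W_n=W\cap V_n$. The function
$1/m_{V_n}-1/m_{W_n}$ vanishes at all $s$ with $G^{(s)}\subset W$, and it is
$O(p^{-n})$ at the remaining $s$. So $\eta_n=3p(\delta_{W_n}-\delta_{V_n})$ tends to
$0$. By Lemma \ref{L5.1} for $V_n/W_n$ and the Hochschild--Serre spectral sequence,
the kernels and the cokernels of the inflation maps
$$H^2(V/V_n,r)\To H^2(V/W_n,r)$$
have width at most $\eta_n$.

Every class in $H^2(V,\A[r+1])$ is inflated from some $V/W$. Taking $n$ with
$\eta_n\le1$ we get b). If $\la\chi,x\ra_r=0$, then there is $W$ such that
$\iota_n(x)$ inflates to zero on $V/W_n$ for all large $n$. Therefore
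$w(x)\ge r-\eta_n+c_n$, and in the limit $w(x)\ge r+c$.
\end{proof}

\subsection{Proof of Proposition \ref{P2.5} in type $0$} \label{S5.3}

Fix a decomposition \eqref{E2.2}, and let $X$ be the space of characters
$U\to\Q_p$ which vanish on the summand $\Z_p$. All non-zero elements of $X$ are
ramified, and $\dim X=\dim\A_U$. Fix a non-zero $\chi\in X$.

Let $\chi'\in X$, $V\subset U$ and $x\in\A_V$. By Proposition \ref{P5.2}b), for
every $r$ there is $y_r\in\A_V$ with $\la\chi',x\ra_r=\la\chi,y_r\ra_r$. By
Proposition \ref{P5.2}a), $w(y_{r'}-y_r)\ge r+c(\chi,V)$ for $r'\ge r$. So the
elements $y_r$ converge in $\A_V$ as $r\to\infty$. Their limit $\theta_{\chi'}x$ is
the unique element of $\A_V$ such that
\begin{equation} \label{E5.1}
\la\chi',x\ra_r=\la\chi,\theta_{\chi'}x\ra_r\qquad\text{for all }r\in\R .
\end{equation}
By uniqueness, $\theta_{\chi'}x$ does not depend on $V$ and is additive in $x$ and
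in $\chi'$. If $\chi'\ne0$, then Proposition \ref{P5.2}a) gives
$$w(\theta_{\chi'}x)=w(x)+c(\chi,V)-c(\chi',V).$$
Taking $x=x_0$ we see that the difference $c(\chi,V)-c(\chi',V)$ does not depend
on $V$.

Conjugation by $g\in U$ preserves $\chi$ and $\chi'$. Applying it to \eqref{E5.1},
with $V$ normal in $U$, we get $g\theta_{\chi'}=\theta_{\chi'}g$. An element
$\varphi\in R_V$ gives equivariant maps $\A[r]\to\A[r-c']$ for some $c'$. Applying
them to \eqref{E5.1} we get $\varphi\theta_{\chi'}x=\theta_{\chi'}\varphi x$. Since
$V$ can be taken arbitrarily small, $\theta_{\chi'}$ is central in $R$. So for
$\chi'\ne0$ it is a homothety in $R_U$.

In particular, $\theta_{\chi'}$ commutes with $\Q_p$, and the map $X\to\A_U$,
$\chi'\mapsto\theta_{\chi'}x_0$, is $\Q_p$-linear and injective. The two spaces have
the same dimension. Hence $y_0=\theta_{\chi'}x_0$ for some non-zero $\chi'$. \qed

\begin{remark}
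We do not know whether (C3) follows from the other conditions when $p$ is odd and
$G$ has type $p$. We also do not know whether (C2) follows from (C0) and (C1), that
is, whether the Hasse--Arf condition alone characterises the ramification
filtration.
\end{remark}

\end{document}
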